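\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gnp}{\mathcal{G}_{n,p}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title{A Short Proof of Sum-of-Squares Lower Bounds\\ for Densest $k$-Subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

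\begin{document}
\maketitle

\begin{abstract}
Densest $k$-Subgraph asks for $k$ vertices of a graph that span as many edges as possible. Jones, Potechin, Rajendran and Xu proved that for $k\le\sqrt n$, Sum-of-Squares of degree $n^\delta$ fails on random instances throughout the regime that the log-density framework predicts to be hard. Their proof rests on a long recursive factorization of the moment matrix into graph matrices.

We give a short, self-contained proof that uses no graph matrices, vertex separators or random matrix norm bounds. Positivity comes from a general inequality: for a truncated planted moment matrix, each small dose of noise divides the expected negative mass by four, up to a tiny error. The inequality needs only a bound on a scalar second moment. When the planted density is at least the ambient density, our pseudoexpectation also satisfies the constraint $\sum_i x_i=k$ exactly, which the earlier work left open.
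\end{abstract}

\section{Introduction}

An instance of Densest $k$-Subgraph consists of an $n$-vertex graph $G$ and an integer $k$, and the task is to find $k$ vertices spanning the largest number of edges. Bhaskara et al.~\cite{BCCFV10} approximate the optimum within $O(n^{1/4+\eta})$ for every $\eta>0$. They found their algorithm by studying Erd\H{o}s--R\'enyi graphs, which are believed to be the hardest inputs.

Strong evidence for this belief comes from the Sum-of-Squares (SoS) hierarchy of semidefinite relaxations. Jones, Potechin, Rajendran and Xu~\cite{JPRX23} showed that on random graphs, SoS of degree $n^\delta$ does essentially no better than the algorithm of~\cite{BCCFV10}. To our knowledge theirs is the only previous proof. Almost all of it is spent showing that one random matrix is positive semidefinite (PSD). This paper replaces that analysis by three short lemmas that do not refer to dense subgraphs at all.

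\subsection{Our contributions}

Throughout,
\[
k=\lfloor n^{\alpha}\rfloor,\qquad p=n^{-\beta},\qquad q=n^{-\gamma}
\]
for constants $\alpha,\beta,\gamma$. The number $n$ is large, and ``with high probability'' means with probability $1-o(1)$. We write $e_G(x)=\sum_{\{i,j\}\in E(G)}x_ix_j$.

\begin{theorem}\label{thm:main}
Let $\alpha\in(0,1/2]$ and $\beta,\gamma\in(0,1)$ satisfy $\gamma>\alpha\beta$. There is $\delta>0$ such that, with high probability over $G\sim\Gnp$, some pseudoexpectation $\pE$ of degree at least $n^\delta$ in Boolean variables $x_1,\dots,x_n$ has the following properties.
\begin{enumerate}
\item (Normalization) $\pE[1]=1$.
\item (Size) $\pE[\sum_i x_i]=k(1\pm o(1))$.
\item (Density) $\pE[e_G]=\frac{k^2q}{2}(1\pm o(1))$.
\item (Feasibility) The moment matrix of $\pE$ is PSD.
\end{enumerate}
If $\gamma\le\beta$, then in addition:
\begin{enumerate}\setcounter{enumi}{4}
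\item (Exact size) $\pE$ satisfies the constraint $\sum_i x_i=k$.
\end{enumerate}
\end{theorem}

Items 1--4 give the main theorem of~\cite{JPRX23} over its whole range of parameters. Item 5 is the strengthening raised in the conclusion of that paper.

\begin{remark}
Item 5 matters. If the size is prescribed only in expectation, one may take all vertices with probability $k/n$ and no vertices otherwise. This has about $knp/2\gg k^2q$ edges in expectation. The exact constraint excludes such mixtures.
\end{remark}

\begin{corollary}\label{cor:gap}
For every $\eta>0$ there is $\delta>0$ such that the degree-$n^\delta$ SoS relaxation of $\max\{e_G(x): x\in\{0,1\}^n,\ \sum_ix_i=k\}$ has integrality gap at least $n^{1/4-\eta}$.
\end{corollary}

\subsection{The log-density framework}

A graph with $n$ vertices and average degree $n^{c}$ has log-density $c$. So $\Gnp$ has log-density $1-\beta$, and $\mathcal G_{k,q}$ has log-density $1-\gamma/\alpha$. For $k\le\sqrt n$, the framework of~\cite{BCCFV10} predicts that a planted subgraph is hard to detect when its log-density is the smaller of the two, that is, when $\gamma>\alpha\beta$. In our proof this threshold comes from a single count of small subgraphs, Lemma~\ref{lem:sigma}.

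\subsection{Our approach}

We start from pseudocalibration~\cite{BHKKMP16}. A planted distribution defines a matrix-valued function $M(G)$, namely the moment matrix of the planted set given $G$, weighted by the likelihood ratio of $G$. It is PSD for every $G$. The candidate solution is its Fourier truncation $M^{\le D}$, and the difficulty is that truncation can destroy positivity.

One consequence of $M\succeq0$ does survive. If $A(G)$ is a matrix polynomial of degree at most $D/2$, then
\[
\E\tr(M^{\le D}AA^\T)=\E\tr(MAA^\T)\ge0 .
\]
To bound the negative eigenvalues we must instead test against an arbitrary function $0\preceq\Pi(G)\preceq\Id$. Adding a little noise to the planted distribution replaces $\Pi$ by a smoothed function $F$, and we write
\[
F=F^2+(F-F^2).
\]
Since $F$ is smooth, the first term is very close to a low-degree square. The second term lies between $0$ and $\frac14\Id$, so it is a test function of the same kind, four times smaller. Hence $m$ rounds of noise, each of rate $1/m$, shrink the negative part by a factor of about $4^{m}$. Together they cost only a constant factor in the planted density. The negative eigenvalues that remain are so small that adding a tiny multiple of the uniform distribution on $k$-sets removes them.

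\subsection{Related work}

\paragraph{Lower bounds for Densest $k$-Subgraph.}
Polynomial SoS gaps were first proved in~\cite{BCGVZ12}, and Sherali--Adams gaps at the log-density threshold in~\cite{BCGVZ12,CM18}. The proof in~\cite{JPRX23} extends the graph matrix method of~\cite{BHKKMP16} with positive minimum vertex separators and an intersection tradeoff lemma. For Planted Clique, the exact size constraint was obtained by Pang~\cite{Pang21}.

\paragraph{Noise and squares.}
The closest technique comes from lower bounds on semidefinite extended formulations. Kothari and Lin~\cite[Section 1.2]{KL26} factor a smoothed PSD-valued function on the uniform cube by splitting off a square, bounding the remainder by a quarter of the original norm, and smoothing again. A related approximation theorem appears in~\cite{Ext26}. Our iteration is the same mechanism, and we claim no novelty for it. What we add is its use on pseudocalibrated moment matrices. For this we apply it to the dual test function, and we control the error in $L^4$ on a very biased cube.

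\paragraph{Heat smoothing.}
Our $L^4$ estimate, Lemma~\ref{lem:approx}, is a biased and dual form of the heat smoothing bound of Mendel and Naor~\cite{MN14}. Its proof, by complex noise rates and a conformal map, follows the method used there and by Eskenazis and Ivanisvili~\cite{EI20}. Contraction estimates like Lemma~\ref{lem:complex} on general product spaces are classical; compare the account of Bourgain's projection theorem in~\cite[Section 10.4]{OD14}.

\paragraph{The low-degree likelihood ratio.}
Conditioning the planted graph to have no small dense subgraph, in order to bound the low-degree second moment, is an idea of Dhawan, Mao and Wein~\cite{DMW23}. Lemma~\ref{lem:sigma} is a version of their calculation. The expectation that low-degree bounds should imply SoS lower bounds goes back to~\cite{HKPRSS17,Hop18}. See~\cite{HKKLMT26} for other rigorous consequences of such bounds.

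\medskip
None of these results is used as a black box.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} defines the candidate pseudoexpectation and computes its value. Section~\ref{sec:positivity} proves the general positivity theorem. Section~\ref{sec:final} combines them to prove Theorem~\ref{thm:main} for $\gamma\le\beta$, together with Corollary~\ref{cor:gap}. When $\gamma>\beta$, the theorem asks for a subgraph \emph{sparser} than a typical one. This case plays no role in integrality gaps, and Appendix~\ref{app:sparse} derives it from the same positivity theorem.

\section{Preliminaries}\label{sec:prelim}

Given the constant $\delta>0$, we set
\begin{equation}\label{eq:params}
d=\lceil n^\delta\rceil,\qquad m=\lceil 10\,d\log_2 n\rceil,\qquad D=2m^{10},\qquad \rho=1-\frac1m,\qquad \tau=\rho^m .
\end{equation}
Thus $D=n^{10\delta+o(1)}$ and $\frac14\le\tau\le1$. The SoS degree will be $2d$.

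\subsection{The Sum-of-Squares algorithm}

\begin{definition}[Pseudoexpectation]
Let $\Lambda$ be a linear functional on real polynomials of degree at most $2d$ in $x_1,\dots,x_n$. It \emph{satisfies the constraint} $g=0$ if $\Lambda[gf]=0$ whenever $\deg g+\deg f\le2d$. It is \emph{positive} if $\Lambda[f^2]\ge0$ whenever $\deg f\le d$. It is a \emph{pseudoexpectation} of degree $2d$ in Boolean variables if $\Lambda[1]=1$ and it satisfies every constraint $x_i^2=x_i$.
\end{definition}

The SoS relaxation of Densest $k$-Subgraph maximizes $\pE[e_G]$ over positive pseudoexpectations that satisfy $\sum_ix_i=k$. These form a convex set.

We identify a set $S\subseteq[n]$ with its indicator vector. Let $U[f]$ be the average of $f(S)$ over all $k$-sets $S$. Then $U$ is feasible for the relaxation. Since $|E(G)|$ is concentrated, with high probability
\begin{equation}\label{eq:uniform}
U[e_G]=|E(G)|\binom k2\Big/\binom n2=\frac{k^2p}{2}(1\pm o(1)).
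\end{equation}

\subsection{Moment matrices}

The \emph{moment matrix} of $\Lambda$ has entries $\Lambda[x_Ix_J]$ for $|I|,|J|\le d$, where $x_I=\prod_{i\in I}x_i$. It has at most $(n+1)^d\le n^{2d}$ rows. Under the Boolean constraints, it is PSD exactly when $\Lambda$ is positive. On $k$-sets a different basis is more convenient.

\begin{fact}\label{fact:basis}
Regard the polynomials of degree at most $d$ as functions on $k$-sets. This space has a basis $\psi=(\psi_1,\dots,\psi_N)^\T$ with $N\le n^{2d}$, $U[\psi\psi^\T]=\Id$, and $\sum_a\psi_a(S)^2=N$ for every $k$-set $S$.
\end{fact}

\begin{proof}
Take any basis that is orthonormal for $U$. The function $\sum_a\psi_a^2$ is the same for all such bases, so it is invariant under permutations of $[n]$. It is therefore constant, and its mean is $N$.
\end{proof}

\subsection{\texorpdfstring{$p$}{p}-biased Fourier analysis and noise}

For a pair $e\in\binom{[n]}2$, let $G_e\in\{0,1\}$ indicate that $e$ is an edge of $G$, and put $\xi_e=G_e/p-1$. For a set $H$ of pairs, let $\xi_H=\prod_{e\in H}\xi_e$, let $V(H)$ be the set of endpoints, and let $v(H)=|V(H)|$. The functions $\xi_H$ form an orthogonal basis under $\Gnp$, and
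\[
\E[\xi_H^2]=\Big(\frac{1-p}{p}\Big)^{|H|}\le p^{-|H|}.
\]
We write $\|f\|_r=(\E|f|^r)^{1/r}$ for scalar functions of $G$. For functions with values in $\mathbb R^{N\times N}$, we write $\ip F{F'}=\E\tr(F^\T F')$ and $\|F\|=\ip FF^{1/2}$. Inequalities such as $F\succeq0$ are meant for every $G$.

\begin{definition}[Degree, truncation and noise]\label{def:noise}
Expand each entry of $F$ in the basis $\xi_H$, and give the term $\xi_H$ \emph{degree} $|H|$. The truncation $F^{\le D}$ keeps the terms of degree at most $D$. For $z\in\mathbb C$, the operator $T_z$ multiplies each term of degree $j$ by $z^j$.
\end{definition}

\begin{fact}\label{fact:noise}
The following hold.
\begin{enumerate}
\item[(a)] $T_sT_t=T_{st}$. Truncation is an orthogonal projection that commutes with $T_t$, and both preserve symmetry. For $t\in[0,1]$, $T_t$ is self-adjoint and $\|T_tF\|\le\|F\|$.
\item[(b)] If $A$ has degree at most $L$, then $AA^\T$ has degree at most $2L$.
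\item[(c)] For $t\in[0,1]$ we have $T_t\Id\preceq\Id$, and $F\succeq0$ implies $T_tF\succeq0$.
\item[(d)] On each entry, $T_z$ acts as a product of operators $Q+z(\id-Q)$, where each $Q$ either averages over some set of the variables $G_e$ or is zero.
\end{enumerate}
\end{fact}

\begin{proof}
Parts (a) and (b) follow from the definition. Parts (c) and (d) follow from the identity $T_z=\prod_e(Q_e+z(\id-Q_e))$, where $Q_e$ averages over $G_e$. (The option $Q=0$ is needed only in Appendix~\ref{app:sparse}.)
\end{proof}

\subsection{Pseudocalibration}\label{sec:calibration}

In this subsection $\alpha\beta<\gamma<\beta$. We plant a graph somewhat denser than required. Put
\[
\eps=\frac{\min\{\alpha,\gamma\}-\alpha\beta}{2},\qquad \delta=\frac{\eps}{31},\qquad q'=n^{-\alpha\beta-\eps},\qquad b=\Big\lfloor q'\binom k2\Big\rfloor .
\]
Then $\eps>0$, and
\begin{equation}\label{eq:slack}
D^3=o(n^\eps),\qquad q'\ge n^\eps q\ge n^\eps p,\qquad kq'\ge(1-o(1))n^\eps,\qquad b=\frac{k^2q'}{2}(1-o(1)).
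\end{equation}

\begin{definition}[Planted distribution]
Call $H$ \emph{dense} if $1\le|H|\le D$ and $v(H)<\beta|H|$. Choose a uniformly random $k$-set $S$ and a uniformly random set $B$ of $b$ pairs inside $S$. Condition on the event that $B$ has no dense subset. Under this conditional law, let $\pi(H)=\Pr[H\subseteq B]$.
\end{definition}

\begin{lemma}[Second moment]\label{lem:sigma}
The conditioning event has probability $1-o(1)$, and
\[
\sigma^2:=\sum_{1\le|H|\le D}\pi(H)^2p^{-|H|}=o(1).
\]
\end{lemma}

\begin{proof}
If $|H|=j\le D$, then $v(H)\le2D$, and at most $n^v(2D)^{2j}$ such sets $H$ have $v(H)=v$. By~\eqref{eq:slack},
\begin{equation}\label{eq:count}
\sum_{1\le|H|\le D}n^{-v(H)-\eps|H|}\le\sum_{j\ge1}\big((2D)^3n^{-\eps}\big)^j=o(1).
\end{equation}
Fix $H$ with $v(H)=v$ and $|H|=j\le D$. Before conditioning,
\[
\Pr[H\subseteq B]\le(k/n)^v(q')^j\le n^{-v-\eps j+\alpha(v-\beta j)} .
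\]
For dense $H$ this is at most $n^{-v-\eps j}$, so \eqref{eq:count} and a union bound give the first claim. After conditioning, $\pi(H)=0$ for dense $H$, and every other probability at most doubles. If $v\ge\beta j$, then since $\alpha\le1/2$,
\[
\pi(H)^2p^{-j}\le4n^{-v-2\eps j-(1-2\alpha)(v-\beta j)}\le4n^{-v-\eps j}.
\]
A second use of \eqref{eq:count} finishes the proof.
\end{proof}

Adding the edges of $B$ to a sample from $\Gnp$ gives the likelihood ratio
\[
L_B(G)=\prod_{e\in B}\frac{G_e}{p}=\sum_{H\subseteq B}\xi_H\ \ge0 .
\]

\begin{definition}[Candidate functional]
For a polynomial $f$, let
\[
\Lambda[f]=T_\tau\big(\E_{S,B}[f(S)L_B]\big)^{\le D}
=\sum_{|H|\le D}\tau^{|H|}\,\E_{S,B}\big[f(S)\one_{H\subseteq B}\big]\,\xi_H(G).
\]
\end{definition}

The value $\Lambda[f]$ depends only on the values of $f$ on $k$-sets. So for every $G$, the functional $\Lambda$ satisfies the constraints $x_i^2=x_i$ and $\sum_ix_i=k$.

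\begin{proposition}\label{prop:value}
With high probability, $\Lambda[1]=1\pm o(1)$ and $\Lambda[e_G]=\tau b\,(1\pm o(1))$.
\end{proposition}

\begin{proof}
Orthogonality gives $\|\Lambda[1]-1\|_2\le\sigma$, and the first claim follows by Chebyshev's inequality.

For the second, let $\pi_e(H)=\Pr[H\subseteq B,\ e\subseteq S]$. Then $\pi_e(H)\le\pi(H)$, with equality if $e\in H$. Also
\[
\sum_e\pi_e(H)=\binom k2\pi(H),\qquad \sum_{e\notin H}\pi(H\cup\{e\})=(b-|H|)\pi(H).
\]
By definition, $\Lambda[e_G]=\sum_{|H|\le D}\sum_e\tau^{|H|}\pi_e(H)\,G_e\xi_H$. Substituting
\[
G_e\xi_H=\begin{cases}(1-p)(\xi_{H\setminus\{e\}}+\xi_H)&\text{if }e\in H,\\ p\,(\xi_H+\xi_{H\cup\{e\}})&\text{if }e\notin H\end{cases}
\]
gives $\Lambda[e_G]=X_-+X_0+X_+$, where
\begin{align*}
X_-&=(1-p)\tau\sum_{|H|<D}\tau^{|H|}(b-|H|)\pi(H)\,\xi_H,\\
X_0&=\sum_{|H|\le D}\tau^{|H|}\Big((1-p)|H|\pi(H)+p\sum_{e\notin H}\pi_e(H)\Big)\xi_H,\\
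X_+&=p\sum_{|H|\le D}\sum_{e\notin H}\tau^{|H|}\pi_e(H)\,\xi_{H\cup\{e\}} .
\end{align*}
By orthogonality, $\|X_--(1-p)\tau b\|_2\le b\sigma$ and $\|X_0\|_2\le(D+pk^2)(1+\sigma)$. Each basis function occurs in at most $D+1$ terms of $X_+$, and $\sum_e\pi_e(H)^2\le k^2\pi(H)^2$. So Cauchy--Schwarz gives
\[
\|X_+\|_2^2\le(D+1)\,p^2\sum_{|H|\le D}k^2\pi(H)^2p^{-|H|-1}\le(D+1)k^2(1+\sigma^2).
\]
By Lemma~\ref{lem:sigma} and~\eqref{eq:slack}, all three norms are $o(b)$. Apply Chebyshev's inequality again.
\end{proof}

\section{Positivity from Noise}\label{sec:positivity}

This section uses nothing about degree and noise beyond Fact~\ref{fact:noise} and the rule that $T_z$ multiplies degree-$j$ terms by $z^j$. Here $m\ge5$ may be any integer, with $D=2m^{10}$, $\rho=1-1/m$ and $\tau=\rho^m$ as in~\eqref{eq:params}.

\subsection{The negative mass}

\begin{definition}[Negative mass]
For a function $F$ with values in real symmetric matrices, let
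\[
\nu(F)=\E\sum_{a}\max\{0,-\lambda_a(F(G))\}=\max_{0\preceq\Pi\preceq\Id}-\ip F\Pi ,
\]
where the $\lambda_a$ are the eigenvalues. The maximum is over matrix-valued functions $\Pi$. It is attained when $\Pi(G)$ projects onto the negative eigenspaces of $F(G)$.
\end{definition}

\begin{theorem}[Positivity from noise]\label{thm:positivity}
Let $M\succeq0$ be any function of $G$ with values in $N\times N$ matrices. Then
\[
\nu\big(T_\tau M^{\le D}\big)\le5N^2\,4^{-m}\,\|M^{\le D}\| .
\]
\end{theorem}

The bound does not depend on $p$, or on the part of $M$ above degree $D$.

\subsection{Low-degree approximation in \texorpdfstring{$L^4$}{L4}}

We will need to approximate the square of a smoothed function in $L^2$, so we approximate the function itself in $L^4$. The first step is to allow complex noise rates. Let $K\subset\mathbb C$ be the convex hull of the disc $\{|z|\le1/3\}$ and the point $1$.

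\begin{lemma}\label{lem:complex}
For $z\in K$, the operator $T_z$ does not increase the $L^4$ norm of any entry.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:noise}(d), it suffices to show that $\|Qf+z(f-Qf)\|_4\le\|f\|_4$ for complex-valued $f$. If $Q=0$, this holds because $|z|\le1$. Now let $Q$ be an average. The left side is convex in $z$ and equals $\|f\|_4$ at $z=1$, so we may assume $|z|\le1/3$.

Condition on the variables that $Q$ does not average. Then $a=Qf$ is a constant and $h=f-a$ has mean zero. Put $R=|a|^2\,\E|h|^2$ and
\[
Y_z=|a+zh|^2-|a|^2=2\operatorname{Re}(\bar azh)+|z|^2|h|^2 .
\]
Then $\E|a+zh|^4=|a|^4+2|z|^2R+\E Y_z^2$. Applying $(s+t)^2\le2s^2+2t^2$ to $Y_z$ and to $|h|^2=Y_1-2\operatorname{Re}(\bar ah)$ gives
\[
\E Y_z^2\le8|z|^2R+2|z|^4\,\E|h|^4,\qquad \E|h|^4\le2\,\E Y_1^2+8R .
\]
Hence, for $|z|\le1/3$,
\begin{align*}
\E|a+zh|^4&\le|a|^4+(10|z|^2+16|z|^4)R+4|z|^4\,\E Y_1^2\\
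&\le|a|^4+2R+\E Y_1^2=\E|a+h|^4 .\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:approx}
Let $\Pi$ be a matrix-valued function with entries in $[-1,1]$. There is a real matrix-valued function $A$ of degree at most $D/2$ such that every entry of $T_\rho\Pi-A$ has $L^4$ norm at most $4^{-m}$.
\end{lemma}

\begin{proof}
For complex $|u|<1$, let $\varphi(u)=1-(1-u)^{1/8}$, using the principal branch. We first check that $\varphi(u)\in K$. We have $(1-u)^{1/8}=re^{\mathrm i\theta}$ with $r<2^{1/8}$ and $|\theta|<\pi/16$. So $\varphi(u)$ lies on the segment from $1$ to $1-2^{1/8}e^{\mathrm i\theta}$. The latter point has modulus at most $(2^{1/8}-1)+\pi/16<1/3$, as required.

Now expand in a power series on the unit disc:
\[
T_{\varphi(u)}\Pi=\sum_{\ell\ge0}u^\ell A_\ell .
\]
A term of degree $j$ in $\Pi$ is multiplied by $\varphi(u)^j$, which has real Taylor coefficients and is divisible by $u^j$. So $A_\ell$ is real and has degree at most $\ell$. By Lemma~\ref{lem:complex}, each entry on the left has $L^4$ norm at most $1$ for all $|u|<1$. By Cauchy's integral formula and the triangle inequality in $L^4$, so does each entry of each $A_\ell$.

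Take $u_0=1-m^{-8}$, so that $\varphi(u_0)=\rho$, and let $A=\sum_{\ell\le m^{10}}u_0^\ell A_\ell$. Each entry of $T_\rho\Pi-A$ has $L^4$ norm at most
\[
\sum_{\ell>m^{10}}u_0^\ell\le m^8e^{-m^2}\le4^{-m},
\]
where the last step uses $m\ge5$.
\end{proof}

\subsection{One round of noise}

\begin{lemma}[Contraction]\label{lem:contract}
If $M\succeq0$ has values in $N\times N$ matrices, then
\[
\nu\big(T_\rho M^{\le D}\big)\le\tfrac14\,\nu\big(M^{\le D}\big)+3N^2\,4^{-m}\,\|M^{\le D}\| .
\]
\end{lemma}

\begin{proof}
Let $0\preceq\Pi\preceq\Id$ and put $F=T_\rho\Pi$. By Fact~\ref{fact:noise}(c), $0\preceq F\preceq\Id$. In particular the entries of $\Pi$ and $F$ lie in $[-1,1]$. Take $A$ from Lemma~\ref{lem:approx}. Since $T_\rho$ is self-adjoint,
\[
\ip{T_\rho M^{\le D}}{\Pi}=\ip{M^{\le D}}{AA^\T}+\ip{M^{\le D}}{F-F^2}+\ip{M^{\le D}}{F^2-AA^\T}.
\]
We bound the three terms from below.
\begin{enumerate}
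\item The degree of $AA^\T$ is at most $D$, so the first term equals $\ip{M}{AA^\T}\ge0$.
\item We have $0\preceq4(F-F^2)\preceq\Id$, so the second term is at least $-\frac14\nu(M^{\le D})$.
\item Write $F^2-AA^\T=F(F-A)^\T+(F-A)A^\T$. The entries of $F$, $A$ and $F-A$ have $L^4$ norms at most $1$, $2$ and $4^{-m}$ respectively. By H\"older's inequality, each of the $N^2$ entries of $F^2-AA^\T$ has $L^2$ norm at most $3N4^{-m}$. So $\|F^2-AA^\T\|\le3N^24^{-m}$, and the third term is at least $-3N^24^{-m}\|M^{\le D}\|$.
\end{enumerate}
The lemma follows because $\Pi$ was arbitrary.
\end{proof}

\subsection{Iterating}

\begin{proof}[Proof of Theorem~\ref{thm:positivity}]
Each $T_\rho^jM$ is PSD, and its truncation $T_\rho^jM^{\le D}$ has norm at most $\|M^{\le D}\|$. Applying Lemma~\ref{lem:contract} to $T_\rho^jM$ for $j=0,\dots,m-1$ gives
\[
\nu\big(T_\tau M^{\le D}\big)\le4^{-m}\nu\big(M^{\le D}\big)+4N^2\,4^{-m}\|M^{\le D}\| .
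\]
Finally, $\nu(M^{\le D})\le\sqrt N\,\|M^{\le D}\|$ by Cauchy--Schwarz.
\end{proof}

\begin{corollary}\label{cor:psd}
Take the parameters~\eqref{eq:params}. If $M\succeq0$, $N\le n^{2d}$ and $\|M^{\le D}\|\le2N$, then with high probability all eigenvalues of $(T_\tau M^{\le D})(G)$ are at least $-n^{-13d}$.
\end{corollary}

\begin{proof}
Since $4^{-m}\le n^{-20d}$, the negative mass is at most $10N^34^{-m}\le10n^{-14d}$. Apply Markov's inequality.
\end{proof}

\section{Proof of the Lower Bound}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\gamma\le\beta$]
If $\gamma=\beta$, then $\pE=U$ works by~\eqref{eq:uniform}. So let $\gamma<\beta$. Take $\delta$, $(S,B)$ and $\Lambda$ from Section~\ref{sec:calibration}, and $\psi$ from Fact~\ref{fact:basis}. Define
\[
M=\E_{S,B}\big[\psi(S)\psi(S)^\T L_B\big]=\sum_H\E_{S,B}\big[\psi(S)\psi(S)^\T\one_{H\subseteq B}\big]\,\xi_H .
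\]
Then $M\succeq0$ and $T_\tau M^{\le D}=\Lambda[\psi\psi^\T]$. The matrix $\psi(S)\psi(S)^\T$ always has Frobenius norm $N$, so the coefficient of $\xi_H$ has Frobenius norm at most $N\pi(H)$. By Lemma~\ref{lem:sigma},
\[
\|M^{\le D}\|\le N\sqrt{1+\sigma^2}\le2N .
\]
By Corollary~\ref{cor:psd}, with high probability the matrix $(\Lambda+U/n)[\psi\psi^\T]=\Lambda[\psi\psi^\T]+\Id/n$ is PSD. Every polynomial of degree at most $d$ agrees on $k$-sets with a linear combination of the $\psi_a$. Hence $\Lambda+U/n$ is positive.

By Proposition~\ref{prop:value}, with high probability
\[
\pE_1=\frac{\Lambda+U/n}{\Lambda[1]+1/n}
\]
is a positive pseudoexpectation of degree $2d$ that satisfies $\sum_ix_i=k$, and
\[
\pE_1[e_G]\ge(1-o(1))\frac b4>\frac{k^2q}2>U[e_G].
\]
The last two inequalities use \eqref{eq:slack} and \eqref{eq:uniform}. So some convex combination $\pE$ of $\pE_1$ and $U$ has $\pE[e_G]=k^2q/2$. It has all five properties.
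\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
We may assume $\eta<1/4$. Take $\alpha=\beta=1/2$ and $\gamma=1/4+\eta/2$. With high probability the relaxation has value $\Omega(n^{3/4-\eta/2})$. Let $t=\lceil2k\ln n\rceil$. Since $k^2p\le k$, the probability that some $k$-set spans at least $t$ edges is at most $n^k(\mathrm{e}k/2t)^t=o(1)$. So the optimum is $O(\sqrt n\log n)$, and the ratio exceeds $n^{1/4-\eta}$.
\end{proof}

\section{Conclusion}

The SoS lower bound for Densest $k$-Subgraph follows from a scalar second moment bound and from the fact that a constant amount of noise costs only a constant factor in density. Theorem~\ref{thm:positivity} does not depend on the problem, so it should apply to other planted problems with these two features.

The method has limits. We have not optimized $\delta$. The second moment must be controlled up to degree about $(d\log n)^{10}$, so the argument does not recover the lower bound for Planted Clique in $\mathcal G_{n,1/2}$. Finally, as in the main theorem of~\cite{JPRX23}, the number of edges is controlled as an objective value and is not imposed as a polynomial identity.

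\appendix
\section{Subgraphs Sparser than the Ambient Graph}\label{app:sparse}

We prove items 1--4 of Theorem~\ref{thm:main} for $\gamma>\beta$. Use the parameters~\eqref{eq:params} with $\delta=\min\{\alpha,\beta\}/31$, so that $D\le k$ and $D^3p=o(1)$. We will construct a pseudoexpectation that looks like an independent set of size $k$, and mix it with $U$. Edge noise would put edges into the planted set, so we use noise that removes vertices from it.

\subsection{Vertex noise}

Index the rows and columns by the $N\le n^{2d}$ sets $I\subseteq[n]$ with $|I|\le d$. Change Definition~\ref{def:noise} by giving the term $\xi_H$ in entry $(I,J)$ the degree $|V(H)\cup I\cup J|$.

\begin{lemma}
Fact~\ref{fact:noise} holds for this degree. Hence so do all the results of Section~\ref{sec:positivity}.
\end{lemma}

\begin{proof}
Part (a) follows from the definition. For (b), entry $(I,J)$ of $AA^\T$ is a sum of products of a term $\xi_H$ from an entry $(I,I')$ and a term $\xi_{H'}$ from the entry $(J,I')$. Such a product is a combination of functions $\xi_{H''}$ with $H''\subseteq H\cup H'$, and
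\[
|V(H'')\cup I\cup J|\le|V(H)\cup I\cup I'|+|V(H')\cup J\cup I'| .
\]
For (c) and (d), let $E_i$ average over all pairs containing the vertex $i$, and let $P_i$ be the diagonal matrix with entries $\one_{i\notin I}$. The map $Q_iF=P_i(E_iF)P_i$ keeps exactly the terms with $i\notin V(H)\cup I\cup J$. Therefore $T_z=\prod_i(Q_i+z(\id-Q_i))$. Each $Q_i$ preserves the PSD order and has $Q_i\Id\preceq\Id$, which gives (c). On each entry $Q_i$ acts as $E_i$ or as zero, which gives (d).
\end{proof}

\subsection{Planting an independent set}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\gamma>\beta$]
Let $S$ contain each vertex independently with probability $r=k/(\tau n)\le4/\sqrt n$. Put $\lambda=p/(1-p)$, so that $1-\lambda\xi_e=(1-G_e)/(1-p)\ge0$ and $\E\xi_e^2=1/\lambda$. Define
\[
M[I,J]=\E_S\Big[\one_{I\subseteq S}\one_{J\subseteq S}\prod_{e\subseteq S}(1-\lambda\xi_e)\Big]
=\sum_Hr^{|V(H)\cup I\cup J|}(-\lambda)^{|H|}\xi_H .
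\]
Then $M\succeq0$. Moreover, $T_\tau M^{\le D}$ is the moment matrix of the functional $\Lambda$ defined by the Boolean constraints and
\[
\Lambda[x_I]=\sum_{H:\ |V(H)\cup I|\le D}(k/n)^{|V(H)\cup I|}(-\lambda)^{|H|}\xi_H .
\]

\emph{Second moment.} For $v\le D$, at most $n^vD^{2j}$ sets $H$ have $v(H)=v$ and $|H|=j$. Since $nr^2\le16$ and $v\le2j$,
\[
\sigma_0^2:=\sum_{H\ne\emptyset,\ v(H)\le D}r^{2v(H)}\lambda^{|H|}\le\sum_{j\ge1}D\,(256D^2\lambda)^j=o(1).
\]
By orthogonality, $\|\Lambda[1]-1\|_2\le\sigma_0$ and $\|M^{\le D}\|\le N\sqrt{1+\sigma_0^2}\le2N$.

\emph{Size.} Only sets $H$ with $v(H)=v\le D$ occur in $\Lambda[\sum_ix_i]$, and the coefficient of $\xi_H$ is
\[
(k/n)^v(-\lambda)^{|H|}\Big(v+\one_{v<D}\,(n-v)\frac kn\Big).
\]
The last factor equals $k$ when $H=\emptyset$ and is always at most $2k$. So $\|\Lambda[\sum_ix_i]-k\|_2\le2k\sigma_0$. With high probability, then, $\Lambda[1]=1\pm o(1)$ and $\Lambda[\sum_ix_i]=k(1\pm o(1))$.

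\emph{Edges.} Let $e=\{i,j\}$. In the sum defining $\Lambda[x_ix_j]$, pair each $H\not\ni e$ with $H\cup\{e\}$. The two have the same set $V(H)\cup\{i,j\}$, so the sum has the factor $1-\lambda\xi_e$. This factor vanishes when $G_e=1$. Hence $\Lambda[e_G]=0$.

\emph{Positivity.} Let $W[f]=\sum_{|J|\le d}f(J)$. Its moment matrix is $ZZ^\T$, where $Z[I,J]=\one_{I\subseteq J}$. By M\"obius inversion, $Z^{-1}$ has entries in $\{0,\pm1\}$, so its operator norm is at most $N$. Thus $ZZ^\T\succeq n^{-4d}\,\Id$. By Corollary~\ref{cor:psd}, the functional $\Lambda+n^{-9d}W$ is positive with high probability. The added term changes the values at $1$, $\sum_ix_i$ and $e_G$ by at most $n^{-9d}Nn^2\le n^{-5}$.

After normalizing, we obtain a positive pseudoexpectation $\pE_0$ of degree $2d$ with $\pE_0[\sum_ix_i]=k(1\pm o(1))$. By~\eqref{eq:uniform}, with high probability
\[
\pE_0[e_G]\le2n^{-5}<\frac{k^2q}{2}<U[e_G].
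\]
So some convex combination $\pE$ of $\pE_0$ and $U$ has $\pE[e_G]=k^2q/2$. It satisfies items 1--4.
\end{proof}

\end{document}
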